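# Extremizers for Fourier restriction to translation–dilation invariant manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biswas and Stovall proved that Fourier extension from the moment curve has extremizers, and that extremizing sequences are precompact modulo symmetries. We give a necessary and sufficient condition for this precompactness for all translation–dilation invariant polynomial manifolds, of any dimension, codimension and degree, at every valid non-endpoint exponent. The condition holds whenever the manifold is polystable. Examples include Parsell–Vinogradov manifolds, complex moment curves and hyperbolic paraboloids in all dimensions. We also characterize when a nontrivial extension estimate exists, and we prove that the Strichartz inequality has extremizers for every nondegenerate signature.

## 1. Introduction

### Previous results

Existence of extremizers and precompactness modulo symmetries are known for all valid non-endpoint scale-invariant $L^p\to L^q$ extension inequalities on:

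- the paraboloid (Stovall [S]);
- the moment curve (Biswas–Stovall [BS1]);
- the cone (Negro–Oliveira e Silva–Stovall–Tautges [NOST]);
- the hyperbolic paraboloid in $\mathbb R^3$ (Bruce–Oliveira e Silva–Stovall [BOS], July 2026).

Monomial curves are studied in [BS2]. For the hyperbolic paraboloid in $\mathbb R^3$, the case $p=2$ goes back to [DMPS].

The problem for manifolds whose dimension and codimension both exceed one is raised in [BS1, §2]. The problem for higher-dimensional hyperbolic paraboloids is raised in [BOS, §1]. We address both, by a method that needs no bilinear or multilinear restriction estimate.

### Setting

A *system* on $\mathbb R^n$ is a space $V=V_1\oplus\dots\oplus V_d$ of real polynomials, with $d\ge2$ and $V_d\neq0$, such that $V_j$ consists of forms of degree $j$, $V_1$ contains all linear forms, and $\partial_aV_j\subset V_{j-1}$ for all $a$ and all $j\ge2$. Fix a basis $\Phi=(\Phi_1,\dots,\Phi_N)$ of $V$ and set
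$$
\omega=\Phi_1\wedge\dots\wedge\Phi_N,\qquad \kappa=\frac1n\sum_j j\dim V_j>1,
$$
$$
Ef(x)=E_\omega f(x)=\int_{\mathbb R^n}e^{ix\cdot\Phi(t)}f(t)\,dt .
$$
Up to a measure-preserving linear change of $x$, this operator depends only on $\pm\omega$. By scaling, an $L^p\to L^q$ bound requires $q=\kappa p'$, which we assume throughout. Let $B_p(\omega)$ be the operator norm, and let $p_*=\sup\{p:B_p(\omega)<\infty\}$.

Write $g^*P=P\circ g$ and $\mathcal O=\{\pm g^*\omega:|\det g|=1\}$. The system is *semistable* if $0\notin\overline{\mathcal O}$, and *polystable* if $\mathcal O$ is closed. If it is semistable, each point of $\overline{\mathcal O}$ represents a semistable system with the same $\kappa$.

For an invertible affine map $\gamma(t)=b+gt$, put
$$
T_\gamma f=|\det g|^{1/p}f\circ\gamma,\qquad \omega^\gamma=|\det g|^{-\kappa}g^*\omega\in\mathcal O .
$$
Translations act unipotently on $V$ modulo constants, so a change of variables gives
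$$
\|E_{\omega^\gamma}T_\gamma f\|_q=\|E_\omega f\|_q. \tag{1}
$$
The *symmetries* are the maps $f\mapsto T_\gamma(e^{iP}f)$ with $P\in\mathbb R\oplus V$ and $\omega^\gamma=\pm\omega$. A sequence is *extremizing* if $\|f_\nu\|_p=1$ and $\|Ef_\nu\|_q\to B_p(\omega)$. We say *precompactness holds* if every extremizing sequence has a subsequence that converges in $L^p$ after applying symmetries. The limit is then an extremizer.

### New results

**Theorem A.** We have $p_*>1$ if and only if $V$ is semistable.

**Theorem B.** Let $1<p<p_*$.

1. Every extremizing sequence has a subsequence for which there are affine maps $\gamma_\nu$ and $P_\nu\in\mathbb R\oplus V$ with
$$\omega^{\gamma_\nu}\to\omega'\in\overline{\mathcal O},\qquad T_{\gamma_\nu}(e^{iP_\nu}f_\nu)\to\phi\ \text{ in }L^p.$$
Here $B_p(\omega')=B_p(\omega)$, and $\phi$ is an extremizer for $E_{\omega'}$.
2. Precompactness holds if and only if $B_p(\omega')<B_p(\omega)$ for all $\omega'\in\overline{\mathcal O}\setminus\mathcal O$.

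In particular, **if $V$ is polystable, then $p_*>1$, and for all $1<p<p_*$ extremizers exist and precompactness holds.**

**Theorem C.** Let $\Phi(t)=(t,Q(t))$, where $Q$ is any nondegenerate quadratic form on $\mathbb R^n$. Then extremizers exist and precompactness holds at $p=2$.

Theorem C does not assume $p_*>2$, which is not known for hyperbolic paraboloids with $n\ge3$ [BOS]. We do not determine $p_*$ or the extremizers. Section 8 gives a semistable system with no extremizer at a non-endpoint exponent, so some condition is needed.

### Examples

Give polynomials the inner product $\langle t^\alpha,t^\beta\rangle=\alpha!\,\delta_{\alpha\beta}$, and give exterior powers the induced one. It is $O(n)$-invariant, and $t_a\partial_b$ has adjoint $t_b\partial_a$. By [RS], $\mathcal O$ is closed if $\omega$ is a critical point of the norm on $\mathcal O$. For an orthonormal basis $(P_i)$ of $V$, this means that the matrix $\big(\sum_i\langle\partial_aP_i,\partial_bP_i\rangle\big)_{a,b}$ is scalar. The following are therefore polystable.

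- Systems invariant under a subgroup of $O(n)$ that acts irreducibly on $\mathbb R^n$. These include the moment curve, the complex moment curve $(z,\dots,z^d)$, and the Parsell–Vinogradov manifolds $(t^\alpha)_{1\le|\alpha|\le d}$.
- The quadrics $(t,\sum\pm t_a^2)$.
- Monomial systems in which all variables have the same total degree. Diagonal matrices show that other monomial systems are not semistable. So *every* valid non-endpoint inequality for a monomial system has extremizers.

Theorem B thus contains the main theorems of [S], [BOS] and [BS1]. For the moment curve, $p_*=(d^2+d+2)/2$ by Drury [D].

**Sources of ideas.** The role of semistability, and the use of coordinates with maximal Jacobian, come from Gressman [G1]. Lemma 2 is akin to the visibility lemma in [G2], with a different proof. Christ [C] used additive combinatorics to study quasi-extremizers. Section 6 adapts the scheme of [S, BS1]. The main new steps are Propositions 3 and 8.

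## 2. Quoted tools

Implicit constants may depend on $\omega$ and $p$. The unit ball is $\mathbb B$, and $kH$ is the $k$-fold sumset of $H$. A basis of $V$ is *unimodular* if its wedge is $\pm\omega$. Semistability is equivalent to
$$
|g^*\omega|\gtrsim|\det g|^\kappa\qquad(g\in GL_n). \tag{2}
$$

**(T1) Semialgebraic sets** [BCR, YC]. A semialgebraic set of bounded complexity has boundedly many components and a cylindrical decomposition of bounded complexity. If it has dimension $r$, its $r$-volume in a fixed ball is bounded. If it has positive codimension, its $\delta$-neighbourhood in that ball has measure $O(\delta)$. By the area formula, a smooth semialgebraic map $\Psi$ of bounded complexity from an $r$-manifold to $\mathbb R^r$ satisfies
$$
\int_G|J(\Psi)|\lesssim|\Psi(G)|, \tag{3}
$$
where $J$ denotes the Jacobian.

**(T2) Balog–Szemerédi–Gowers** [T, §5]. Let $G\subset\mathbb R^N$ be bounded and open, with $\|1_G*1_G\|_2^2\ge|G|^3/M$ and $M\ge2$. Then there are a bounded symmetric open set $H$ and a point $\xi$ with $|G\cap(\xi+H)|\gtrsim M^{-C}|G|$ and $|kH|\lesssim_kM^{C_k}|G|$ for all $k$.

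**(T3) Stationary sets** [BGZZ, Theorem 1.1]. If $S$ is a bounded semialgebraic set of bounded complexity and $\deg P\le d$, then
$$\Big|\int_Se^{iP}\Big|\lesssim\sup_c|\{t\in S:c\le P(t)\le c+1\}|.$$
The cited theorem treats semialgebraic phases on a cube. To get this form, rescale, use the phase $\lambda t_1$ off $S$, and let $\lambda\to\infty$.

**(T4) Van der Corput** [SW]. On a fixed ball or cube, $|\int e^{iP}|\lesssim(1+\|P\|)^{-1/d}$ for $\deg P\le d$. Here $\|P\|$ is the norm modulo constants.

**(T5) Invariants** [KN]; see also [G1]. Let $SL_N(\mathbb R)$ act on a finite sum of exterior powers of $\mathbb R^N$. There are finitely many homogeneous invariant polynomials $I$ of positive degree such that
$$\inf_g|gv|\lesssim\max_I|I(v)|^{1/\deg I}.$$
Indeed, by Kempf–Ness the generating invariants have no common zero on the compact set of unit vectors that are minimal in their orbits. Apply this to a point of least norm in the orbit closure of $v$.

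We also use *positivity*. If $|f|\le F$, $|f'|\le F'$ and $m\in\mathbb N$, then Plancherel's theorem gives $\|Ef\|_{2m}\le\|EF\|_{2m}$ and $\|Ef\,Ef'\|_{2m}\le\|EF\,EF'\|_{2m}$.

## 3. Sets with small sumsets

Assume $V$ is semistable. For compact $\Omega\subset\mathbb R^n$ put
$$w(\Omega)=|k(\Phi(\Omega)-\Phi(\Omega))|,$$
where $k=k(n,N)$ is fixed in Lemma 2. Under dilations, $w(\Omega)$ scales like $|\Omega|^\kappa$.

**Lemma 1.** Let $\Omega$ be bounded with $0<|\Omega|\le1$, and put $a_m=\|E1_\Omega\|_{2m}^{2m}$. Suppose $E1_\Omega\in L^m$ and $a_m\le Ma_{2m}$, where $M\ge2$. Then some compact $\Omega'\subset\Omega$ satisfies
$$|\Omega'|\gtrsim M^{-C},\qquad w(\Omega')\lesssim M^C/a_m.$$
The constants do not depend on $m$.

*Proof.* Let $\mu=\Phi_*(1_\Omega\,dt)$. Then $u=\mu^{*m}$ is a continuous function of compact support, with $\|u\|_1\le1$, $a:=\|u\|_2^2\sim a_m$, and $\|u*u\|_2^2\gtrsim a/M$.

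Let $G=\{\eta a<u<a/\eta\}$, where $\eta=c/M$ and $c$ is small. The part of $u$ where $u\le\eta a$ has $L^2$ norm at most $\sqrt{\eta a}$. The part where $u\ge a/\eta$ has $L^1$ norm at most $\eta$. By Young's inequality, $\|(u1_G)*(u1_G)\|_2^2\gtrsim a/M$. Hence
$$|G|^3\ge\|1_G*1_G\|_2^2\gtrsim M^{-5}a^{-3},\qquad |G|\lesssim M/a.$$
By (T2) there are $H$ and $\xi$ with $|2kH|\lesssim M^C/a$ and $\mu^{*m}(\xi+H)\gtrsim M^{-C}$. Since $\mu$ has mass at most one, $\mu(\xi'+H)\gtrsim M^{-C}$ for some $\xi'$. Take a large compact subset of $\Omega\cap\Phi^{-1}(\xi'+H)$. ∎

**Lemma 2.** There is $k=k(n,N)$ with the following property. If $w(\Omega)\le1$ and $L\in\mathbb N$, then $V$ has a unimodular basis $(P_i)$ such that
$$
\int_{\Omega\cap\{|R_j|\le1\ \forall j\}}|J(P_{i_1},\dots,P_{i_r},R_{r+1},\dots,R_n)|\lesssim_L1 \tag{4}
$$
for all $0\le r\le n$, all indices, and all rational functions $R_j$ of degree at most $L$.

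*Proof.* The case $r=0$ is (3). For $1\le r\le n$, let $\mathcal K_r\subset\bigwedge^r\mathbb R^N$ consist of the vectors
$$
\int_{Z\cap\Omega}(\wedge^rD\Phi(t))\,\tau(t)\,d\mathcal H^r(t).
$$
Here $Z$ is the regular part of a level set of some $(R_{r+1},\dots,R_n)$, and $\tau$ is a measurable field of $r$-vectors tangent to $Z$ with $|\tau|\le1$. For $r=n$ take $Z=\mathbb R^n$.

It suffices to find $g\in SL_N$ that maps every $\mathcal K_r$ into a ball of radius $O_L(1)$. Indeed, the components $P_i$ of $g\Phi$ then satisfy $\int_{Z\cap\Omega}|dP_{i_1}\wedge\dots\wedge dP_{i_r}|\lesssim_L1$, and the coarea formula gives (4).

Each $\mathcal K_r$ is bounded, by (T1). Choose from $\mathcal K_r$ a basis of its span with at least half the supremal volume, and pad it with zeros to length $\binom Nr$. By Cramer's rule, every element of $\mathcal K_r$ is a combination of these vectors with coefficients of size at most 2. Let $v$ be the tuple of all chosen vectors, over all $r$. It lies in a representation depending only on $n$ and $N$. By (T5), it suffices to show $|I(v)|\lesssim_L1$ for finitely many fixed invariants $I$.

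By the first fundamental theorem for $SL_N$, multilinear invariants of vectors are spanned by products of determinants. So $I(v)$ is a fixed linear combination of contractions of tensors $v_1\otimes\dots\otimes v_m$ against $l$ determinants. Here $m=\deg I$, each $v_j\in\mathcal K_{r_j}$ is an entry of $v$, and $\sum r_j=lN$.

For $a\in\mathbb R^{l\times m}$, define $\iota_j:\mathbb R^N\to\mathbb R^{lN}$ by $\iota_j\xi=(a_{1j}\xi,\dots,a_{lj}\xi)$, and set
$$
F(a)=\bigwedge_{j=1}^m(\wedge^{r_j}\iota_j)v_j\in{\textstyle\bigwedge^{lN}}\mathbb R^{lN}=\mathbb R.
$$
Consider a contraction in which $v_j$ gives $m_{ij}$ of its indices to the $i$th determinant. By Laplace expansion, it is a fixed multiple of the coefficient of $\prod a_{ij}^{m_{ij}}$ in $F$. Since $F$ has degree at most $n$ in each variable, it suffices to bound $F(a)$ for $a_{ij}\in\{0,\dots,n\}$.

For such $a$, $|F(a)|$ is at most the integral over $\prod_j(Z_j\cap\Omega)$ of the absolute Jacobian of
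$$
(t^1,\dots,t^m)\mapsto\Big(\sum_ja_{ij}\Phi(t^j)\Big)_{i\le l}.
$$
Choose $k\ge n\max_I\deg I$. Each of the $l$ components then takes values in a translate of $k(\Phi(\Omega)-\Phi(\Omega))$. So (3) gives $|F(a)|\lesssim_Lw(\Omega)^l\le1$. ∎

Where $J(u)\ne0$, we write $\partial/\partial u_a$ for the coordinate vector fields of $u=(u_1,\dots,u_n)$. Thus $\partial R/\partial u_a=J(u_1,\dots,R,\dots,u_n)/J(u)$, with $R$ in the $a$th place.

**Proposition 3.** Let $w(\Omega)\le1$ and $|\Omega|>0$, and put $\beta=\frac{\kappa+1}{\kappa-1}$. There are a unimodular basis $(P_i)$, a rational map $s=(s_1,\dots,s_n)$ of bounded degree, and a subset of $\Omega$ of measure $\gtrsim|\Omega|$ on which
$$
|s_a|\le1,\qquad|\Omega|^{\beta}\lesssim|J(s)|\lesssim|\Omega|^{-1},\qquad|\partial P_i/\partial s_a|\lesssim|\Omega|^{-1-\beta}.
$$

*Proof.* **Construction.** The functions below have degree at most some $L(n,d)$, whatever basis is used. Take $(P_i)$ from Lemma 2 for that $L$.

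Start with $\mathcal F_0=\{P_i\}$ and $\Omega_{-1}=\Omega$. For $j=0,\dots,d-1$, pigeonhole to find an $n$-tuple $u^j$ from $\mathcal F_j$ and a set $\Omega_j\subset\Omega_{j-1}$ of comparable measure on which $|J(u^j)|$ is maximal among all such tuples. Every member of
$$\mathcal F_j'=\{\partial R/\partial u^j_a:R\in\mathcal F_j,\ a\le n\}$$
is then bounded by 1 on $\Omega_j$. Put $\mathcal F_1=\mathcal F_0'\cup\{\epsilon t_1,\dots,\epsilon t_n\}$, where $\epsilon>0$ is so small that $|\epsilon t|\le1$ on $\Omega$. For $j\ge1$ put $\mathcal F_{j+1}=\mathcal F_j\cup\mathcal F_j'$. The differentials of each family span, so the maximal Jacobians are nonzero.

Let $y=u^0$ and $s=u^{d-1}$. Then $|s_a|\le1$ on $\Omega_{d-1}$.

**A pointwise inequality.** Fix $t\in\Omega_{d-1}$ and define two Euclidean norms on $\mathbb R^n$:
$$|v|_s=|Ds(t)v|,\qquad|v|_+^2=|Ds(t)v|^2+|Dy(t)v|^2.$$
Choose a basis $(e_a)$ that is orthonormal for the first and orthogonal for the second. Put
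$$r_a=|e_a|_+\ge1,\qquad\sigma=|J(s)(t)|,\qquad\Delta=\sigma\prod_a r_a.$$
By Cauchy–Binet, $\Delta^2$ is the sum of the squared Jacobians of the $n$-element subtuples of $(y,s)$. We claim that
$$
\sigma^{\kappa-1}\Delta^{\kappa+1}\gtrsim1. \tag{5}
$$

Let $P=\sum c_iP_i$ with $|c|=1$. Suppose its derivatives of orders $1,\dots,j-1$ vanish at $t$, where $j\le d$. If $X^i$ is a coordinate field of $u^i$, then by construction
$$D^jP(t)(X^0,\dots,X^{j-1})=X^{j-1}\cdots X^0P(t)=O(1).$$
For $i\ge1$ the entries of $u^i$ lie in $\mathcal F_{d-1}$, so $|Du^i(t)v|\lesssim|v|_s$. Therefore
$$
|D^jP(t)(v_1,\dots,v_j)|\lesssim|v_1|_+|v_2|_s\cdots|v_j|_s. \tag{6}
$$

Let $g$ have columns $r_a^{-1/2}e_a$, so that $|\det g|=(\sigma\Delta)^{-1/2}$. If $j\ge2$, then (6) and the symmetry of $D^jP$ give
$$|D^jP(t)(e_{a_1},\dots,e_{a_j})|\lesssim\min_ir_{a_i}\le\prod_ir_{a_i}^{1/2}.$$
So the degree $j$ Taylor term of $P$ at $t$ has bounded pullback under $g$. If $j=1$, the $a$th coefficient of that pullback is $O(r_a^{1/2})$.

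Now choose a basis of $V$ that is orthonormal in the coordinates $c$ and adapted to the filtration by the order of vanishing of $P-P(t)$ at $t$. The map $P\mapsto P(t+\cdot)-P(t)$ is a unipotent automorphism of $V$. Hence the leading Taylor terms of this basis form a unimodular basis of $V$, and exactly $n$ of them are linear. By (2) and Hadamard's inequality,
$$
(\sigma\Delta)^{-\kappa/2}\lesssim|g^*\omega|\lesssim\prod_a r_a^{1/2}=(\Delta/\sigma)^{1/2}.
$$
This is (5).

**Conclusion.** By (4), $\int_{\Omega_{d-1}}\Delta\lesssim1$. So $\sigma\le\Delta\lesssim|\Omega|^{-1}$ on half of $\Omega_{d-1}$. There (5) gives $\sigma\gtrsim|\Omega|^\beta$, and (6) gives $|\partial P_i/\partial s_a|\lesssim\max_a r_a\le\Delta/\sigma$. ∎

**Corollary 4.** Let $\Omega$ be compact with positive measure. Then $|\Omega|^\kappa\lesssim w(\Omega)$. Moreover, there is a bounded semialgebraic set $S$, of complexity at most $C_0(n,d)$, with
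$$|S\cap\Omega|\gtrsim|\Omega|,\qquad|S|^{\kappa-1}|\Omega|^{\kappa+1}\lesssim w(\Omega)^2.$$

*Proof.* If $w(\Omega)\le1$, Proposition 3 forces $|\Omega|\lesssim1$. Scaling gives the first claim. For the second, scale so that $w(\Omega)=1$. Let $S$ be the intersection of $\{\max_a|s_a|\le1,\ |J(s)|\ge c|\Omega|^\beta\}$ with a ball containing $\Omega$. By (3), $|S|\lesssim|\Omega|^{-\beta}$. ∎

## 4. Proof of Theorem A

**Necessity.** If $|\det g|=1$, then $|E1_{g\mathbb B}|\gtrsim1$ on the set $\{x:|g^*(x\cdot\Phi)|\le c\}$. This set has measure $\sim|g^*\omega|^{-1}$. So a bound with $q<\infty$ implies $|g^*\omega|\gtrsim1$.

**Sufficiency.** Call a bounded semialgebraic set of complexity at most $C_0$ a *cell*.

**Lemma 5.** If $S$ is a cell and $q>N+1+\kappa$, then $\|E1_S\|_q\lesssim|S|^{1-\kappa/q}$.

*Proof.* Scale so that $|S|=1$. Call a tuple $(t^0,\dots,t^N)$ *wide* if $|\det(\Phi(t^i)-\Phi(t^0))_{i\ge1}|\ge c\epsilon^\kappa$. We first show that if $S'\subset S$ and $|S'|\ge\epsilon$, then wide tuples make up a proportion $\gtrsim1$ of $(S')^{N+1}$.

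Sample $m$ independent uniform points of $S'$. By Cramer's rule, all their images lie in the parallelepiped $\Phi(t^0)+\sum_i[-1,1](\Phi(t^i)-\Phi(t^0))$ associated with a subtuple of largest determinant. If $c$ is small, Corollary 4 shows that the parallelepiped of a tuple that is not wide has $\Phi$-preimage of measure at most $\epsilon/2$. So the probability that no subtuple is wide is at most $m^{N+1}2^{N+1-m}$. This is less than $1/2$ for a suitable $m=m(N)$. A union bound now gives the asserted proportion.

If $|E1_S(x)|>C\epsilon$, then (T3) gives such a set $S'$ on which $x\cdot\Phi$ oscillates by at most 1. For a fixed wide tuple, the set of $x$ for which $x\cdot\Phi$ oscillates by at most 1 on that tuple has measure $O(\epsilon^{-\kappa})$. By Fubini's theorem,
$$\epsilon^{N+1}|\{|E1_S|>C\epsilon\}|\lesssim\epsilon^{-\kappa}.$$
Since $|E1_S|\le1$, the lemma follows. ∎

Let $\Omega$ be bounded with $|\Omega|=1$. We decompose it in stages $\lambda=1,2,4,\dots$. At stage $\lambda$, as long as some cell of measure at most $\lambda$ meets the remaining set in measure greater than $1/\lambda$, remove that intersection. Let $\Omega_\lambda$ be the set removed at stage $\lambda$. A large ball is a cell, so these sets partition $\Omega$ up to a null set.

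Fix an even integer $m_0>N+1+\kappa$, and write $a_m=\|E1_{\Omega_\lambda}\|_{2m}^{2m}$. This is nonincreasing in $m$. Since $\Omega_\lambda$ is covered by at most $\lambda$ cells of measure at most $\lambda$, positivity and Lemma 5 give $\|E1_{\Omega_\lambda}\|_{m_0}\lesssim\lambda^2$. In particular $a_{m_0}\lesssim\lambda^{2m_0}$.

Suppose that $m\ge m_0$, $a_m\ge\lambda^{-c}$ and $a_{2m}\ge\lambda^{-c}a_m$. Then Lemma 1 and Corollary 4 give a cell $S$ with
$$|S|\lesssim\lambda^{Cc},\qquad|S\cap\Omega_\lambda|\gtrsim\lambda^{-Cc},$$
with constants independent of $m$. Fix $c$ with $Cc<1$. For large $\lambda$, such a cell contradicts the termination of stage $\lambda/2$.

So for large $\lambda$, each doubling of $m$ divides $a_m$ by at least $\lambda^c$ until $a_m<\lambda^{-c}$. The number of doublings needed is bounded independently of $\lambda$ and $\Omega$. Hence there is a fixed $m$ with $a_m\lesssim\lambda^{-c}$ for all $\lambda$. Summing over $\lambda$ gives $\|E1_\Omega\|_{2m}\lesssim1$.

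By scaling, this is a restricted type estimate with $q=2m$. Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound gives $p_*>1$. ∎

## 5. An inverse theorem

Proposition 3 produces a curved chart. We now show that, in the case of interest, the chart is essentially affine.

**Lemma 6.** If $V$ is semistable, every polynomial vector field preserving $\mathbb R\oplus V$ is affine.

*Proof.* These fields form a Lie algebra $\mathfrak g$. It is finite-dimensional, since their coefficients lie in $\mathbb R\oplus V$. It contains the constant fields and the Euler field $e$. So $\mathfrak g=\bigoplus_{j\ge-1}\mathfrak g_j$, where the fields in $\mathfrak g_j$ have homogeneous coefficients of degree $j+1$. By bracketing with constant fields, it suffices to prove $\mathfrak g_1=0$.

The property $\mathfrak g_1\ne0$ survives linear changes of variables. It also survives limits of systems, as one sees by normalizing a field. So we may replace $\omega$ by a point of least norm in $\overline{\mathcal O}$. Identify a matrix $A$ with the field $At\cdot\nabla$. Minimality gives $\langle A\omega,\omega\rangle=0$ for every traceless $A$.

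If $A\in\mathfrak g_0$, then $A\omega=(\operatorname{tr}_VA)\omega$. If $A$ is also traceless, it follows that $A\omega=0$, and then
$$|A^T\omega|^2=|A\omega|^2+\langle[A,A^T]\omega,\omega\rangle=0.$$
Adding multiples of $e$, we conclude that $\mathfrak g_0$ is closed under transposition and that $\operatorname{tr}_VA=\kappa\operatorname{tr}A$ on $\mathfrak g_0$.

Let $\mathsf k$ be the Killing form of $\mathfrak g$. Its kernel $\mathfrak n$ is a graded ideal. On polynomial vector fields, $\operatorname{ad}A^T$ is the adjoint of $\operatorname{ad}A$. So $\mathsf k(A,A^T)>0$ for $0\ne A\in\mathfrak g_0$, and $\mathfrak n_0=0$. Bracketing with constant fields gives $\mathfrak n_j=0$ for all $j\ge0$.

We have $\mathsf k(\mathfrak g_i,\mathfrak g_j)=0$ unless $i+j=0$. Hence $\mathfrak g_j=0$ for $j\ge2$, and the $\mathfrak g_0$-module $\mathfrak g_1$ is dual to $\mathfrak g_{-1}/\mathfrak n_{-1}$.

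Take $X\in\mathfrak g_1$ and $Y\in\mathfrak g_{-1}$, and let $A=[X,Y]$. As a commutator, $A$ is traceless on $\mathbb R\oplus V$. So $\operatorname{tr}A=0$, and $\operatorname{ad}A$ is traceless on $\mathfrak g_{-1}$. Elements of $\mathfrak n_{-1}$ commute with $Y$, and they commute with $X$ because $\mathfrak n_0=0$. So $\operatorname{ad}A$ vanishes on $\mathfrak n_{-1}$. By duality it is traceless on $\mathfrak g_1$. Therefore
$$\mathsf k(X,Y)=\mathsf k([e,X],Y)=\mathsf k(e,A)=\operatorname{tr}_{\mathfrak g_1}\operatorname{ad}A-\operatorname{tr}_{\mathfrak g_{-1}}\operatorname{ad}A=0.$$
This holds for all $Y$, so $X\in\mathfrak n_1=0$. ∎

**Lemma 7.** Let $V$ be semistable and let $(P_i)$ be a unimodular basis. Let $\psi$ be a smooth map into $\mathbb R^n$ defined near $z\in\mathbb R^n$, and put $g=D\psi(z)$. Suppose $|\det g|\sim1$ and $|D^j(P_i\circ\psi)(z)|\lesssim1$ for $1\le j\le2d$. Then
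$$|g^*\omega|\lesssim1,\qquad|g^{-1}D^2\psi(z)|\lesssim1,$$
uniformly in $\psi$ and in the basis.

*Proof.* After translations, $z=\psi(z)=0$. Let $\mathcal J$ be the algebra of $2d$-jets of functions vanishing at 0. By hypothesis, $\psi^*\omega$ is bounded in $\bigwedge^N\mathcal J$. Grade this space by total degree. The lowest component of $\psi^*\omega$ has degree $n\kappa$ and equals $g^*\omega$. This proves the first bound.

Suppose the second bound fails along a sequence $\psi_\nu=g_\nu\circ\chi_\nu$. Then
$$\lambda_\nu=\max_{2\le j\le2d}|D^j\chi_\nu(0)|^{1/(j-1)}\to\infty.$$
Pass to a subsequence along which $g_\nu^*\omega\to\omega'$. By (2), $\omega'$ represents a semistable system $V'$. We may also assume that the jets of $\tilde\chi_\nu(z)=\lambda_\nu\chi_\nu(z/\lambda_\nu)$ converge to a jet $\chi$. Then $\chi\ne\mathrm{id}$ and $D\chi(0)=I$.

The component of $\tilde\chi_\nu^*(g_\nu^*\omega)$ of degree $n\kappa+i$ is $\lambda_\nu^{-i}$ times that of $\psi_\nu^*\omega$. Hence $\chi^*\omega'=\omega'$. So $\chi^*$ is a nontrivial unipotent automorphism of $\mathcal J$ that preserves $V'$.

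Its logarithm is a nonzero derivation $X$ preserving $V'$. The coefficients $Xt_a$ lie in $V'$ and vanish to second order. For $P\in V'$, the polynomial $\sum_a(Xt_a)\partial_aP$ has degree less than $2d$, so truncation has no effect on it. Thus $X$ is a non-affine polynomial field preserving $\mathbb R\oplus V'$. This contradicts Lemma 6. ∎

Call an ellipsoid $K=\gamma(\mathbb B)$ *$A$-Knapp* if $|\omega^\gamma|\le A$. This property is invariant under translations and dilations. Given $1<p<p_*$, fix $p_0\in(p,p_*)$ and put $q_0=\kappa p_0'<q$.

**Proposition 8.** Let $1<p<p_*$ and $\epsilon>0$. There is $A$ such that, whenever $|f|\le1_\Omega$, $|\Omega|\le1$ and $\|Ef\|_q\ge\epsilon$, some $A$-Knapp ellipsoid $K$ satisfies
$$|K|\le A,\qquad|K\cap\Omega|\ge1/A.$$

*Proof.* Constants may depend on $\epsilon$, and we may assume $\Omega$ is bounded. Fix an integer $m>q$. Since $\|Ef\|_{q_0}\lesssim1$, Hölder's inequality gives $\|Ef\|_{4m}\gtrsim1$. By positivity, $1\lesssim a_{2m}\le a_m\lesssim1$ in the notation of Lemma 1.

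Apply Lemma 1, a bounded dilation, and Proposition 3. We obtain a subset of $\Omega$ of measure $\gtrsim1$ on which
$$|s_a|\le1,\qquad|J(s)|\sim1,\qquad|\partial P_i/\partial s_a|\lesssim1.$$
If a rational function $R$ of bounded degree is $O(1)$ on such a set, then (3) shows that $|\partial R/\partial s_a|\,|J(s)|$ has integral $O(1)$ over it. Use this and Chebyshev's inequality repeatedly. We get $\Omega'\subset\Omega$, of measure $\gtrsim1$, on which $|\partial_s^\alpha P_i|\lesssim1$ for $1\le|\alpha|\le2d$.

Lemma 7 therefore applies to the local inverse $\psi_t$ of $s$ at each $t\in\Omega'$. So, for suitable constants, $\Omega'$ lies in the set $U$ of points $t$ at which $s$ is defined and
$$\max_a|s_a(t)|<2,\qquad|J(s)(t)|>c,\qquad|(D\psi_t)^{-1}D^2\psi_t|(s(t))<C.$$
This set is open and semialgebraic, of bounded complexity.

Take a cylindrical decomposition adapted to $\{(s(t),t):t\in U\}$. Over each open piece of the base $\mathbb R^n$, this set consists of boundedly many graphs of inverse branches of $s$. Let $Y$ be the union of the other pieces of the base. By (T1), the cubes of a $\delta$-grid that meet $Y\cap[-2,2]^n$ have total measure $O(\delta)$. By (3), so does their preimage in $U$.

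Fix a small $\delta\sim1$. Then there are a cube $I$ and an inverse branch $\psi:I\to U$ with $|\psi(I)\cap\Omega'|\gtrsim1$. Choose $t_0$ in this intersection and put $g=D\psi(s(t_0))$. Then $|\det g|\sim1$, and $|g^*\omega|\lesssim1$ by Lemma 7.

The matrix function $M=g^{-1}D\psi$ satisfies $|DM|\lesssim|M|$ on $I$, and it equals the identity at $s(t_0)$. By Gronwall's inequality it is bounded on $I$. Hence $\psi(I)\subset t_0+Cg\mathbb B$, which is the required ellipsoid. ∎

## 6. Proof of Theorem B

Write $B=B_p(\omega)$. We begin with four facts.

**(a) $q>\max(p,p')$.** Clearly $q>p'$. For the other inequality, take $m$ widely separated $L^{p_0}$-normalized dilates $f_j$ of the indicator of an annulus. Their supports are disjoint, and the functions $|Ef_j|^{q_0}$ have mass $\gtrsim1$ on disjoint sets. The average of $|\sum\pm Ef_j|^{q_0}$ over all signs is at least $\max_j|Ef_j|^{q_0}$. So $m^{1/q_0}\lesssim m^{1/p_0}$ for all $m$, and $q>q_0\ge p_0>p$.

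**(b) Continuity.** Let $\omega_\nu\in\mathcal O$ converge to $\omega'$. Represent these vectors by bases $\Phi^\nu\to\Phi'$, with operators $E_\nu$ and $E'$. Then $B_p(\omega')\le B$, and $E_\nu\phi\to E'\phi$ in $L^q$ for each $\phi\in L^p$.

The first claim follows from (1) and Fatou's lemma. For step functions $\phi$, (T4) and dominated convergence give convergence in $L^r$ for large $r$. Interpolate with the uniform $L^{q_0}$ bound, then use density.

**(c) A dichotomy.** Consider operators $f\mapsto T_{\gamma_\nu}(e^{iP_\nu}f)$ with $P_\nu$ real of degree at most $d$. Along a subsequence, either they tend weakly to zero, or $\gamma_\nu$ converges in the affine group and the operators converge strongly.

To see this, test on indicators of cubes. If $\gamma_\nu$ leaves every compact set, the normalized overlaps of the supports tend to zero. If $\gamma_\nu$ converges and $\|P_\nu\|\to\infty$, use (T4). In the remaining case a subsequence converges strongly.

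**(d) Orthogonality.** Let $K_\nu=\gamma_\nu(\mathbb B)$ and $K'_\nu=\gamma'_\nu(\mathbb B)$ be $A$-Knapp, and suppose $\gamma_\nu^{-1}\gamma_\nu'$ leaves every compact set. If $|f_\nu|\lesssim|K_\nu|^{-1/p}1_{K_\nu}$ and $|f'_\nu|\lesssim|K'_\nu|^{-1/p}1_{K'_\nu}$, then
$$\|Ef_\nu\,Ef'_\nu\|_{q/2}\to0.$$

It suffices to prove this along subsequences. By (1) we may take $K_\nu=\mathbb B$ and replace $E$ by $E_\nu$ as in (b). Write $\gamma'_\nu(t)=b_\nu+g_\nu t$.

If $|\det g_\nu|$ tends to $0$ or $\infty$, choose distinct $p_\pm\in(1,p_*)$ with $1/p_++1/p_-=2/p$. One of the norms $\|f'_\nu\|_{p_\pm}$ tends to zero, and Hölder's inequality concludes.

Now let $|\det g_\nu|\sim1$. We claim that the linear maps $L_\nu x=(x\cdot\Phi^\nu)\circ\gamma'_\nu$, taken modulo constants, are unbounded. If $g_\nu$ is unbounded, the linear forms show this. Otherwise we may assume $|b_\nu|\to\infty$ and $b_\nu/|b_\nu|\to v$. It then suffices to find a quadratic form $P$ in the limit system $V'$ with $\partial_vP\ne0$. If there were none, $\partial_v$ would annihilate every $V'_j$ with $j\ge2$. Stretching the direction $v$ by $\lambda$ would then multiply $\omega'$ by $\lambda$, contradicting (2) as $\lambda\to\infty$.

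So along a subsequence $\|L_\nu x\|\to\infty$ for almost every $x$. By (T4) and dominated convergence, $E_\nu1_{\mathbb B}\,E_\nu1_{K'_\nu}\to0$ in $L^{2m}$ for large $m$. Positivity and interpolation with the $L^{q_0/2}$ bound prove (d).

Now let $(f_\nu)$ be extremizing. We pass to subsequences freely, and we write $o_\epsilon(1)$ for quantities tending to zero with $\epsilon$.

### Step 1: frequency localization

For each $\epsilon>0$ there is $A$ such that every unit vector $f\in L^p$ has a decomposition, with disjoint supports,
$$
f=\sum_{j\le A}f^j+r,\qquad\|Er\|_q\le\epsilon,\qquad|f^j|\le A|K^j|^{-1/p}1_{K^j}, \tag{7}
$$
where the $K^j$ are $A$-Knapp.

Indeed, real interpolation gives $E:L^{p,q}\to L^q$. So discarding all pieces $f1_{\{2^i\le|f|<2^{i+1}\}}$ of $L^p$ norm less than $\eta$ changes $Ef$ by $O(\eta^{1-p/q})$ in $L^q$. At most $\eta^{-p}$ pieces remain. Rescale each to have support of measure one. Remove ellipsoids using Proposition 8 until the extension of what remains has norm less than $\epsilon\eta^p/2$. This takes boundedly many steps, and (7) follows for small $\eta$.

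Apply (7) to $f_\nu$, with $K_\nu^j=\gamma_\nu^j(\mathbb B)$. We may assume that each sequence $(\gamma^j_\nu)^{-1}\gamma_\nu^{j'}$ either converges or leaves every compact set. Convergence defines an equivalence relation on the indices. Let $F_\nu^c$ be the sum of the pieces in the class $c$. Use (d), Hölder's inequality, and the elementary bound
$$\Big||\textstyle\sum u_c|^q-\sum|u_c|^q\Big|\lesssim_A\sum_{c\ne c'}|u_c||u_{c'}|^{q-1}.$$
They give
$$
(B-\epsilon)^q\le\liminf_\nu\sum_c\|EF^c_\nu\|_q^q\le B^p\liminf_\nu\max_c\|EF_\nu^c\|_q^{q-p}.
$$
So for one class, $F_\nu=F^c_\nu$ satisfies $\|EF_\nu\|_q\ge B-o_\epsilon(1)$ for large $\nu$. By disjointness of supports, $\|f_\nu-F_\nu\|_p=o_\epsilon(1)$.

Let $\gamma_\nu=\gamma_\nu^j$ for some $j$ in this class, and put $G_\nu=T_{\gamma_\nu}F_\nu$. The $G_\nu$ are uniformly bounded and supported in a fixed ball. We may assume $\omega^{\gamma_\nu}\to\omega'$, and we use the notation of (b).

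### Step 2: modulations

The functions $u_\nu=E_\nu G_\nu$ are uniformly Lipschitz and bounded in $L^{q_0}$. Choose $\eta>0$ such that $\int_{|u_\nu|\le\eta}|u_\nu|^q\le\epsilon$ for all $\nu$. The sets $\{|u_\nu|>\eta\}$ are covered by boundedly many unit balls. After merging balls, they are covered by a fixed number of balls of fixed radius, whose centres $x_\nu^j$ diverge from one another.

Put $e_\nu^j=e^{ix^j_\nu\cdot\Phi^\nu}$, and assume $e_\nu^jG_\nu\rightharpoonup\phi^j$ in $L^p$. Then $u_\nu(x_\nu^j+\cdot)\to E'\phi^j$ pointwise and boundedly. Hence
$$
B^q-o_\epsilon(1)\le B^q\sum_j\|\phi^j\|_p^q. \tag{8}
$$

Let $\rho=\min(p,p')$. As in [S], we claim that
$$
\sum_j\|\phi^j\|_p^{\rho'}\le1. \tag{9}
$$
On any fixed cube with normalized measure, the $e_\nu^j$ are asymptotically orthonormal, by (T4). So the map $c\mapsto\sum c_je^j_\nu$ has norm at most $1+o(1)$ from $\ell^\rho$ to $L^{p'}$ of the cube. This follows from Riesz–Thorin if $p'\ge2$, and from Hölder's inequality if $p'\le2$. For step functions $h_j$ on a common grid, Minkowski's inequality then gives
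$$
\Big|\sum_j\int\phi^jh_j\Big|\le\limsup_\nu\Big\|\sum_je^j_\nu h_j\Big\|_{p'}\le\Big\|\Big(\sum_j|h_j|^\rho\Big)^{1/\rho}\Big\|_{p'}\le\Big(\sum_j\|h_j\|_{p'}^\rho\Big)^{1/\rho}.
$$
Duality proves (9).

Since $q>\rho'$ by (a), (8) and (9) give an index $j$ with $\|\phi^j\|_p\ge1-o_\epsilon(1)$. Weak lower semicontinuity gives $\liminf_\nu\|(e_\nu^jG_\nu+\phi^j)/2\|_p\ge\|\phi^j\|_p$. By uniform convexity,
$$\limsup_\nu\|e_\nu^jG_\nu-\phi^j\|_p=o_\epsilon(1).$$

### Step 3: convergence

A diagonal argument now gives one subsequence with the following property. For each integer $l\ge4$ there are $\phi_l\in L^p$ and operators $U_\nu^lf=T_{\gamma_\nu^l}(e^{iP_\nu^l}f)$, with $P_\nu^l\in\mathbb R\oplus V$, such that $\omega^{\gamma_\nu^l}$ converges and
$$\limsup_\nu\|U_\nu^lf_\nu-\phi_l\|_p\le1/l.$$
Put $W_\nu=U^4_\nu(U_\nu^l)^{-1}$. Then $\limsup_\nu\|W_\nu\phi_l-\phi_4\|_p\le\frac12<\|\phi_4\|_p$. So no subsequence of $W_\nu$ tends weakly to zero, and by (c) the set $\{W_\nu\phi_l\}_\nu$ is precompact.

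The sequence $U_\nu^4f_\nu$ is eventually within $2/l$ of this set, for every $l$. It is therefore totally bounded, and a subsequence converges to a unit vector $\phi$. Let $\omega'=\lim\omega^{\gamma_\nu^4}$. By (1) and (b), $\|E_{\omega'}\phi\|_q=B\ge B_p(\omega')$. This proves part 1.

### Step 4: the criterion

The set $\mathcal O$ is an orbit of a real algebraic group, so it is locally closed. Hence the orbit map is open, and $\overline{\mathcal O}\setminus\mathcal O$ is closed and invariant.

Suppose the strict inequalities in part 2 hold. Then $\omega'\in\mathcal O$ in part 1. By openness we can write $\gamma_\nu=\sigma_\nu\circ k_\nu$, where $\omega^{\sigma_\nu}=\pm\omega$ and $k_\nu$ converges in the affine group. So $T_{\sigma_\nu}(e^{iP_\nu}f_\nu)$ converges, and precompactness holds.

Conversely, suppose a strict inequality fails. By (b), $B_p(\omega')=B$ for some $\omega'\in\overline{\mathcal O}\setminus\mathcal O$. Also $B_{p_0}(\omega')<\infty$, so part 1 applies to $\omega'$. Replacing $\omega'$ by a point of its orbit closure, we may assume that $E_{\omega'}$ has a unit extremizer $\phi$.

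Choose $\gamma_\nu$ with $\omega^{\gamma_\nu}\to\pm\omega'$. By (b), $T_{\gamma_\nu}^{-1}\phi$ is extremizing for $E_\omega$. Suppose a subsequence converged after symmetries with affine parts $\sigma_\nu$. By (c), $\gamma_\nu^{-1}\sigma_\nu$ would converge along a further subsequence, say to $\gamma$. Then $(\omega')^\gamma=\pm\omega$, contradicting $\omega'\notin\mathcal O$. ∎

## 7. Proof of Theorem C

We may take $Q=\sum\pm t_a^2$. Here $q=2(n+2)/n$. Let $U(\tau)$ be the Fourier multiplier with symbol $e^{i\tau Q}$. Then $Ef(\cdot,\tau)$ is a constant multiple of $U(\tau)\check f$, and
$$
U(\tau)v(x)=c_\pm|\tau|^{-n/2}\int e^{-iQ(x-y)/4\tau}v(y)\,dy. \tag{10}
$$
On $v=\check f$, the symmetries are generated by the $U(\tau)$, translations, linear modulations, and the linear maps preserving $Q$ up to a factor.

We use three known estimates for $u(\tau)=U(\tau)v$ with $\|v\|_2=1$:

- $\|u\|_{L^a_\tau L^b_x}\lesssim1$ when $2/a+n/b=n/2$ and $(a,b)$ is near $(q,q)$ [KT];
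- $\|u\|_{L^{q,2}}\lesssim1$ ([BSe] and scaling);
- $\|u\|_{L^2_\tau H^{1/2}_x}\lesssim1$ on each fixed bounded region [KPV].

Let $v=v_\nu$ belong to an extremizing sequence. All constants below are uniform in $\nu$. Our first goal is a nonzero weak limit modulo symmetries.

The Lorentz bound gives $\|u\|_{L^{q,\infty}}\gtrsim1$. So after a dilation, the sets $F_\tau=\{x:|u(\tau,x)|>1\}$ satisfy $\int|F_\tau|\,d\tau\gtrsim1$. The mixed-norm bounds give $\int|F_\tau|^{1\pm\theta}d\tau\lesssim1$ for some $\theta>0$. Hence $|F_\tau|\sim1$ on a set of times $I$ with $|I|\sim1$. Define
$$\Lambda(h)=\int_I\langle u(\tau),h_\tau\rangle\,d\tau.$$
Then $\Lambda(h)\gtrsim1$ for $h_\tau=1_{F_\tau}u(\tau)/|u(\tau)|$.

Suppose a family $r_\tau$ is bounded in $L^1\cap L^2$, and $\sup_\tau\|Er_\tau\|_{q_1}\le\delta$ for some $q_1\in(q,\infty]$. Then for each $\eta\in(0,1)$,
$$
|\Lambda(r)|^2\le\iint_{I\times I}|\langle U(\tau-\sigma)r_\sigma,r_\tau\rangle|\,d\sigma\,d\tau\lesssim\eta+\eta^{n/2}+C_\eta\delta. \tag{11}
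$$
For $|\tau-\sigma|<\eta$ this uses unitarity, and for $|\tau-\sigma|>1/\eta$ it uses the decay in (10). In between, (10) expresses $|U(\tau-\sigma)r_\sigma|$ in terms of $|Er_\sigma|$, through a change of variables with Jacobian $\sim_\eta1$. Hölder's inequality then applies.

We use (11) twice. All choices below can be made measurably in $\tau$, by choosing from countable dense families.

First take $q_1=2q$, which corresponds to an exponent $p_1<2\le p_*$. By Proposition 8, we can remove boundedly many $A$-Knapp ellipsoids of measure $\sim1$ from each $F_\tau$, so that the remaining part $r_\tau$ of $h_\tau$ has $\|Er_\tau\|_{q_1}\le\delta$. Fix $\eta$, and then $\delta$, small. By (11) and pigeonholing, we may assume that $|h_\tau|\le1_{K_\tau}$ for a single such ellipsoid $K_\tau$, and that still $|\Lambda(h)|\gtrsim1$.

Next take $q_1=\infty$ and a new, smaller $\delta$. Start with $r_\tau=h_\tau$. As long as $|\langle r_\tau,e^{iP}1_{K_\tau}\rangle|>\delta$ for some $P\in V$, subtract from $r_\tau$ its orthogonal projection onto $e^{iP}1_{K_\tau}$. This stops after $O(\delta^{-2})$ steps. The remainder is supported in $K_\tau$ and its $L^2$ norm has not increased, so it is bounded in $L^1\cap L^2$ independently of $\delta$. By (11), there are $\tau\in I$ and $P\in V$ with
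$$|\langle u(\tau),e^{iP}1_{K_\tau}\rangle|\gtrsim1.$$

The orbit $\mathcal O$ is closed. So, as in Step 4, the ellipsoids obtained for $v_\nu$ converge along a subsequence, after symmetries, to an ellipsoid $K$. Using symmetries also to remove $\tau$ and the linear part of $P$, we get
$$|\langle v_\nu,e^{ic_\nu Q}1_K\rangle|\gtrsim1$$
for some $c_\nu\in\mathbb R$. If $c_\nu$ has a bounded subsequence, then $v_\nu$ has a nonzero weak limit point. Otherwise put $\tau_\nu=1/(4c_\nu)\to0$. By (10),
$$|\tau_\nu|^{n/2}\,\big[U(\tau_\nu)(e^{ic_\nu Q}1_K)\big](\tau_\nu x)=c_\pm e^{-i\tau_\nu Q(x)/4}\int_Ke^{i\nabla Q(x)\cdot y/4}dy.$$
The right side converges in $L^2$ along a subsequence. Applying the same symmetries to $v_\nu$ again gives a nonzero weak limit point.

So we may assume $v_\nu\rightharpoonup v\ne0$. We finish as in [FVV]. Low frequencies converge locally uniformly, and the local $H^{1/2}$ bound controls high frequencies. Hence $U(\tau)v_\nu\to U(\tau)v$ in $L^2_{\rm loc}(\mathbb R^{n+1})$, and almost everywhere along a subsequence. The Brezis–Lieb lemma and orthogonality in $L^2$ give
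$$1\le\|v\|_2^q+(1-\|v\|_2^2)^{q/2}.$$
Since $q>2$ and $v\ne0$, this forces $\|v\|_2=1$. So $v_\nu\to v$ strongly. ∎

## 8. A system without extremizers

Write $t=(t',t'')\in\mathbb R^2\times\mathbb R^2$, with $t'=(t_1,t_2)$, and let
$$\Phi(t)=(t,\ |t'|^2,\ |t''|^2+t_1^2).$$
Let $\mathcal P$ be the extension operator for the paraboloid in $\mathbb R^3$. Its norm $A_p$ from $L^p$ to $L^{2p'}$ is finite for some $p>2$ [TVV]. Put $F(t',z)=\mathcal P[f(t',\cdot)](z)$, where $z=(x'',\tau)$. Then
$$Ef(\cdot,z)=\mathcal P[e^{i\tau t_1^2}F(\cdot,z)].$$
Minkowski's inequality gives $B_p\le A_p^2$, so $p_*>2$. The maps $(t',t'')\mapsto(\lambda t',t''/\lambda)$, with $\lambda\to0$, degenerate this system to a product of two paraboloids. So $B_2=A_2^2$, by (b).

Suppose $f$ is an extremizer for $p=2$. By Foschi [F], the extremizers of $\mathcal P$ are the isotropic Gaussians $e^{a|t|^2+b\cdot t+c}$. So $f(t',\cdot)$ is zero or such a Gaussian for almost every $t'$. Equality in Minkowski's inequality forces $|F(t',z)|$ to be a function of $t'$ times a function of $z$. A Gaussian is determined, up to a constant factor, by the modulus of its extension. Hence $f=f_1(t')f_2(t'')$.

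But then $e^{i\tau t_1^2}f_1(t')$ must be an isotropic Gaussian for almost every $\tau$, which is impossible. So this valid, scale-invariant, non-endpoint inequality has no extremizer.
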